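\documentclass[12pt]{amsart}

\usepackage{amssymb}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Freiman models of polynomial size]{Freiman models of polynomial size for sets of integers}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
By a theorem of Green and Ruzsa, a finite subset $A$ of an abelian group with
$|A+A|\le K|A|$ is Freiman $s$-isomorphic to a subset of a group of order at
most $f(s,K)|A|$. They also showed that $f$ cannot in general be a polynomial
in $K$.

We prove that a polynomial bound does hold for sets of integers: the whole of
$A$ has a model of prime order at most $K^{2s+2+o(1)}|A|$. We then determine
all the abelian groups in which a polynomial bound holds, and we show that in
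every other abelian group the loss is exponential in $K$.
\end{abstract}

\maketitle

\section{\bf Introduction}

All groups in this paper are abelian and are written additively. For a finite
nonempty subset $A$ of a group, $kA-lA$ stands for the set of the elements
$a_1+\dots+a_k-b_1-\dots-b_l$ with $a_i,b_j\in A$. We write $U\ll V$ when
$U\le CV$ for an absolute constant $C$, and we put $e(x)=\exp(2\pi ix)$.
Throughout, $s\ge2$ is an integer and $K\ge2$ is a real number.

A bijection $\phi$ from $A$ onto a subset of another group is a Freiman
$s$-isomorphism when, for all $a_i,b_i\in A$,
$$
\sum_{i=1}^s a_i=\sum_{i=1}^s b_i
\quad\Longleftrightarrow\quad
\sum_{i=1}^s \phi(a_i)=\sum_{i=1}^s \phi(b_i).
$$
A finite group containing such an image of $A$ is called an $s$-model of $A$.
We denote by $m_s(A)$ the least order of an $s$-model of $A$.

Models are used to turn a set with $|A+A|\le K|A|$ into a dense subset of a
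finite group. When $A\subset\Z$, Ruzsa's lemma \cite{Ru} provides a model of
order at most $K^{O(s)}|A|$, but only for a subset of $A$ with at least
$|A|/s$ elements. Green and Ruzsa \cite[Proposition 1.2]{GR} modelled the whole
set, in any abelian group, with the bound
\begin{equation}\label{eq:GR}
m_s(A)\le (10sK)^{10K^2}|A|.
\end{equation}
They also discussed whether the factor in \eqref{eq:GR} could be made
polynomial in $K$. They showed that it can in $\mathbb{F}_2^n$, and they gave
examples, in groups with torsion, where it is at least $\exp(c\sqrt K)$.

This leaves the case of the integers, which to our knowledge has remained
open. Freiman's theorem places an isomorphic copy of $A$ in an interval of
length $\exp(K^{O(1)})|A|$, and the set $\{0,1,2,4,\dots,2^k\}$ shows that for
intervals an exponential loss is unavoidable. If one then reduces modulo a
prime, chosen by counting the prime divisors of the elements of $sA-sA$, the
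dependence on $K$ becomes polynomial but a factor $\log|A|$ appears. Our main
result has neither loss.

\begin{thm}\label{th1}
There is an absolute constant $C$ with the following property. Let $A$ be a
finite subset of a torsion-free abelian group such that $|A+A|\le K|A|$, and
put
$$
\Theta=K(\log 2K)^{C}(\log s)\,|(s+1)A-sA|.
$$
\begin{itemize}
\item[i)] For every $L\ge2$, the group $\Z/p\Z$ is an $s$-model of $A$ for all
but $O(\Theta/\log L)$ of the primes $p\in(L,2L]$.
\item[ii)] In particular $A$ has an $s$-model of prime order
$$
p\ll \Theta\le K^{2s+2}(\log 2K)^{C}(\log s)\,|A|.
$$
\end{itemize}
\end{thm}

Thus $m_s(A)\le K^{O(s)}|A|$. The exponent has the right order of magnitude
in $s$, because a basis $A$ of $\Z^K$ satisfies
$m_s(A)\ge|sA|\ge K^{s-1}|A|/s!$. We do not know whether the factor $K$ in
$\Theta$ is needed.

With Theorem \ref{th1} we can decide, for each ambient group, whether a
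polynomial bound holds.

\begin{thm}\label{th2}
Let $\Gamma$ be an abelian group and $T$ its torsion subgroup.
\begin{itemize}
\item[i)] Suppose that $\{qx\,:\,x\in T\}$ is finite for some squarefree
integer $q\ge1$. Then there is a constant $C_\Gamma$ such that
$m_s(A)\le K^{C_\Gamma s}|A|$ for every finite $A\subset\Gamma$ with
$|A+A|\le K|A|$.
\item[ii)] Otherwise there are arbitrarily large $K$ and finite sets
$A\subset\Gamma$ with $|A+A|\le K|A|$ and $m_2(A)\ge 2^{K/9}|A|$.
\end{itemize}
\end{thm}

The same arguments give the order of growth of the best constant in
\eqref{eq:GR}. Let $f(s,K)$ be the supremum of $m_s(A)/|A|$ over all finite
sets with $|A+A|\le K|A|$ in all abelian groups.

\begin{cor}\label{cor3}
For fixed $s$ and $K\to\infty$ we have $f(s,K)=\exp(K^{1+o(1)})$.
\end{cor}

The upper bound in this corollary comes from Sanders' form of Freiman's
theorem by a lattice argument, which is given in Section \ref{s2}. In
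Section \ref{s3} we obtain polynomial models of an order which need not be
prime. Theorem \ref{th1} is proved in Section \ref{s4}, and
Theorem \ref{th2} and Corollary \ref{cor3} in Section \ref{s5}.

Here is the idea behind Theorem \ref{th1}. We first arrange that the elements
of $sA-sA$ are integers smaller than $R|A|$ in absolute value, where $R$ is
exponential in a power of $K$. If one of them has a divisor larger than $|A|$,
then the complementary divisor is smaller than $R$. We therefore use only
moduli without prime factors below $R$. This restriction costs a factor
$\log R$ rather than $R$.

\section{\bf Some classical estimates and a compression lemma}\label{s2}

We collect the known facts on which the proofs rely.

\begin{enumerate}

\item A group homomorphism restricts to a Freiman $s$-isomorphism of $A$ onto
its image if and only if its kernel meets $sA-sA$ in $\{0\}$ only.
Translations are Freiman $s$-isomorphisms, and every Freiman $s$-isomorphism
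is a Freiman $2$-isomorphism.

\item If $|A+A|\le K|A|$, then $|kA-lA|\le K^{k+l}|A|$ for all $k,l\ge0$. This
is the Pl\"unnecke--Ruzsa inequality (see \cite[Chapter 6]{TV}).

\item If $A$ is a finite subset of an abelian group $\Gamma$ and
$|A+A|\le K|A|$, then a translate of $A$ lies in a set
$$
M=H+\{x_1g_1+\dots+x_rg_r\,:\,x_i\in\Z,\ |x_i|\le N_i\},
$$
where $H$ is a finite subgroup, $g_i\in\Gamma$, the $N_i$ are positive
integers, and
$$
1\le r\le\kappa,\qquad |M|\le e^{\kappa}|A|,\qquad
\kappa\ll K(\log 2K)^{O(1)}.
$$
This is the theorem of Green and Ruzsa \cite{GR} with the bounds of Sanders
\cite[Section 11]{Sa}; see also Schoen \cite{Sc}. Any polynomial bound for
$\kappa$, such as the one in \cite{GR}, would be enough to obtain models of
polynomial size.

\item Let $\Lambda$ be a lattice in a real vector space of dimension
$\rho\ge1$ and let $\Omega$ be a compact symmetric convex body in that space.
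Then there are linearly independent linear forms $u_1,\dots,u_\rho$, taking
integer values on $\Lambda$, such that $\lambda_i=\max_\Omega|u_i|$ satisfy
\begin{equation}\label{eq:gn}
\lambda_1\cdots\lambda_\rho\le(\rho!)^2\,|\Omega\cap\Lambda|.
\end{equation}
To see this, give $\Lambda$ covolume $1$ and let the $u_i$ realize the
successive minima of the polar body $\Omega^\circ$ in the dual lattice. Then
\eqref{eq:gn} follows from the inequalities of Minkowski, Mahler and van der
Corput (see \cite{GL}), which read respectively
$$
\lambda_1\cdots\lambda_\rho\vol\Omega^\circ\le2^\rho,\qquad
\vol\Omega\,\vol\Omega^\circ\ge\frac{4^\rho}{(\rho!)^2},
$$
and $\vol\Omega\le2^\rho|\Omega\cap\Lambda|$.

\item For $L\ge2$, the number of primes in $(L,2L]$ has order of magnitude
$L/\log L$. For $R\ge4$ and $L\ge R^2$, there are $\gg L/\log R$ positive
integers up to $L$ with no prime factor smaller than $R$ (see
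\cite[Chapter III.6]{Te}).

\item Let $R\ge4$ and $Z>1$, and let $\mathcal{Q}$ be the set of the positive
squarefree integers with no prime factor smaller than $R$. Then, with
$\varphi$ denoting Euler's function,
$$
\sum_{q\in\mathcal{Q},\ q\le Z}\frac1{\varphi(q)}
\ge\prod_{p<R}\Big(1-\frac1p\Big)\log Z\gg\frac{\log Z}{\log R}
$$
(see \cite[Section 3.2]{MV}, together with Mertens' theorem).

\item If $X$ lies in a set of $N$ consecutive integers, then the large sieve
inequality \cite{MV2} gives
$$
\sum_{q\le Q}\ \sum_{\substack{1\le a\le q\\(a,q)=1}}
\Big|\sum_{x\in X}e\Big(\frac{ax}{q}\Big)\Big|^2\le(N+Q^2)|X|.
$$

\end{enumerate}

From now on we put
\begin{equation}\label{eq:R}
R=\exp\big(C_1K(\log 2K)^{C_1}\log s\big),
\end{equation}
where $C_1$ is a large absolute constant. In particular $R\ge4$. The next lemma
is a variant of the familiar passage from a progression to a proper one (see
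\cite[Chapter 3]{TV}). We prove it because we want the logarithm of the loss to
be almost linear in the rank.

\begin{lemma}\label{lem4}
Let $A$ be a finite subset of an abelian group $\Gamma$ with $|A+A|\le K|A|$.
Then there are a finite group $F$, an integer $N\ge1$ and a set
$A'\subset\Z\oplus F$, Freiman $s$-isomorphic to $A$, such that
$$
N|F|\le R|A|\qquad\text{and}\qquad sA'-sA'\subset(-N,N)\times F.
$$
If $\Gamma$ is torsion-free, we may take $F=\{0\}$.
\end{lemma}

\begin{proof}
After a translation we have $A\subset M$, with $M$ as in Property 3. Let
$B=\prod_{i}[-N_i,N_i]\subset\R^r$ and $E=\Z^r\oplus H$, and define
$\pi:E\to\Gamma$ by $\pi(x,h)=h+\sum_i x_ig_i$. For an integer $t\ge1$ we put
$E_t=(tB\cap\Z^r)\times H$. Let
$$
U=E_{2s}\cap\ker\pi,\qquad \Delta=E/\langle U\rangle,
$$
and let $\Delta_t$ be the image of $E_t$ in $\Delta$.

The map $\pi$ induces a homomorphism $\bar\pi:\Delta\to\Gamma$ whose kernel
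meets $\Delta_{2s}$ in $\{0\}$ only. Since
$s\Delta_1-s\Delta_1\subset\Delta_{2s}$, Property 1 shows that $\bar\pi$ is a
Freiman $s$-isomorphism from $\Delta_1$ onto $M$. Let $A_1\subset\Delta_1$ be
the set corresponding to $A$. As $E_t$ is covered by $t^r$ translates of $E_1$,
we have
\begin{equation}\label{eq:cover}
|\Delta_t|\le t^r|M|.
\end{equation}

Let $W\subset\R^r$ be the subspace spanned by the first components of the
elements of $U$. It is spanned by integer vectors, so the image $\Lambda$ of
$\Z^r$ in $\R^r/W$ is a lattice. Let $\Omega$ be the image of $B$ in $\R^r/W$,
let $\theta:\Delta\to\Lambda$ be the natural surjection, and put
$F=\ker\theta$. We claim that
\begin{equation}\label{eq:lift}
\theta^{-1}(\Omega\cap\Lambda)\subset\Delta_{rs+1}.
\end{equation}
Choose elements $(z_j,h_j)\in U$, at most $r$ in number, such that the $z_j$
form a basis of $W$. If $(x,h)\in E$ and $x\in B+W$, write $x=y+\sum_jc_jz_j$
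with $y\in B$ and $c_j\in\R$, and let $n_j$ be an integer nearest to $c_j$. Then
$(x,h)-\sum_jn_j(z_j,h_j)$ has the same image in $\Delta$ as $(x,h)$. Its first
component lies in $(rs+1)B$, because $z_j\in2sB$. This proves \eqref{eq:lift}.

By \eqref{eq:cover} and \eqref{eq:lift}, the group $F$ is finite and
\begin{equation}\label{eq:count}
|F|\,|\Omega\cap\Lambda|\le(rs+1)^r|M|.
\end{equation}
Since $\Lambda$ is free, we may identify $\Delta$ with $\Lambda\oplus F$, in
such a way that $\theta$ is the first projection.

If $\Lambda=\{0\}$, put $N=1$ and $u=0$. Otherwise let $\rho\le r$ be the rank
of $\Lambda$, and take $u_i$ and $\lambda_i$ as in Property 4. The body $\Omega$
contains generators of $\Lambda$, so $\lambda_i\ge1$. Put
$b_i=\lfloor2s\lambda_i\rfloor+1\le3s\lambda_i$ and
$$
N=b_1\cdots b_\rho,\qquad
u=u_1+b_1u_2+\dots+b_1\cdots b_{\rho-1}u_\rho.
$$
For $d\in2s\Omega\cap\Lambda$ we have $|u_i(d)|\le b_i-1$ for all $i$, and hence
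$|u(d)|<N$. If moreover $u(d)=0$, then $b_1$ divides $u_1(d)$, which must
therefore vanish. In the same way $u_2(d),\dots,u_\rho(d)$ vanish in turn, so
that $d=0$.

In both cases, Property 1 shows that $(d,y)\mapsto(u(d),y)$ is a Freiman
$s$-isomorphism from $A_1$ onto a set $A'\subset\Z\oplus F$, and
$sA'-sA'\subset(-N,N)\times F$. By \eqref{eq:gn} and \eqref{eq:count},
$$
N|F|\le(3s)^r(r!)^2(rs+1)^re^{\kappa}|A|\le R|A|
$$
when $C_1$ is large enough.

Finally, if $\Gamma$ is torsion-free, then $F\subset\ker\bar\pi$, and so
$F\cap\Delta_{2s}=\{0\}$. In this case $u\circ\theta$ is already a Freiman
$s$-isomorphism on $A_1$, and the factor $F$ can be dropped.
\end{proof}

\section{\bf A first polynomial bound, without primality}\label{s3}

The main point is easiest to see when the modulus is allowed to be composite.
The bound is then even a little smaller than in Theorem \ref{th1}.

\begin{prop}\label{prop5}
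Let $A$ be a finite subset of a torsion-free abelian group with
$|A+A|\le K|A|$. Then $A$ has a cyclic $s$-model of order
$$
m\ll|sA-sA|\log R.
$$
\end{prop}

\begin{proof}
Put $n=|A|$ and $D=sA-sA$. A Freiman $s$-isomorphism need not preserve the
cardinality of $D$, but a Freiman $2s$-isomorphism does. We therefore apply
Lemma \ref{lem4} with $2s$ in place of $s$, which replaces $R$ by a number at
most $R^2$. Writing $R_1=R^2$, we may thus assume that
$$
A\subset\Z\qquad\text{and}\qquad D\subset(-R_1n,R_1n).
$$
By Property 1, it suffices to find a modulus $m$ of the required size which
divides no nonzero element of $D$. Let $L=C_2|D|\log R_1$, where $C_2$ is a
large absolute constant, and note that $n\le|D|\le L$.

Suppose first that $L\le R_1^2$. Every $d\in D$ then satisfies $|d|<R_1^3$, so
a nonzero $d$ has at most $3\log R_1/\log L$ prime factors larger than $L$.
Hence at most $3L/(C_2\log L)$ primes of $(L,2L]$ divide a nonzero element of
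$D$. By Property 5, some prime of this interval divides none of them.

Suppose now that $L>R_1^2$. Let $\mathcal{M}$ be the set of the integers in
$(n,L]$ with no prime factor smaller than $R_1$. By Property 5, there is an
absolute constant $c>0$ such that
$$
|\mathcal{M}|\ge\frac{cL}{\log R_1}-n>|D|
$$
for $C_2$ large enough. If $m\in\mathcal{M}$ divides a nonzero $d\in D$, then
$|d|/m<R_1$, so all the prime factors of $d/m$ are smaller than $R_1$. Thus $m$
is the largest divisor of $d$ having no prime factor smaller than $R_1$, and it
is determined by $d$. Each nonzero element of $D$ therefore rules out at most
one element of $\mathcal{M}$, and at least one remains.
\end{proof}

When $\log n$ is much larger than $\log R$, there are fewer primes up to $L$
than elements in $D$, so this count cannot produce a prime modulus. To go
further we use the fact that $D+A$ is not much larger than $D$.

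\section{\bf Proof of Theorem \ref{th1}}\label{s4}

Put $n=|A|$ and $D=sA-sA$. We apply Lemma \ref{lem4} with $2s+1$ in place of
$s$. A Freiman $(2s+1)$-isomorphism is an $s$-isomorphism, and it preserves the
cardinality of $D+A=(s+1)A-sA$. Since $2s+1\le s^3$, we may put $R_2=R^3$ and
assume that
\begin{equation}\label{eq:small}
A\subset\Z,\qquad D\subset(-N,N),\qquad N\le R_2n.
\end{equation}
As $A-A\subset D$, each of the sets $A$ and $D+A$ lies in a set of $3N$
consecutive integers.

\medskip
\noindent\textbf{First step:} We need a majorant, with small Fourier
coefficients, for the integers having no prime factor in an interval
$[R_2,Z]$. The following one is Selberg's weight, expanded as in the work of
Ramar\'e and Ruzsa \cite{RR}.

\begin{lemma}\label{lem6}
For every $Z>1$ there are a number $J\gg\log Z/\log R_2$ and a function
$\nu:\Z\to[0,\infty)$ with the following properties:
\begin{itemize}
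\item[i)] $\nu(x)=1$ if $x$ is divisible by no prime of $[R_2,Z]$;
\item[ii)] we have
$$
\nu(x)=\sum_{q\le Z^2}\alpha_q\sum_{\substack{1\le a\le q\\(a,q)=1}}
e\Big(\frac{ax}{q}\Big),
$$
where $|\alpha_1|\le1/J$ and $|\alpha_q|\le4/(R_2J)$ for $q>1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathcal{Q}$ be the set of the positive squarefree integers with no prime
factor smaller than $R_2$. For a prime $p$, put $\psi_p(x)=-1$ if $p\mid x$ and
$\psi_p(x)=1/(p-1)$ otherwise. For $q\in\mathcal{Q}$ let
$\psi_q=\prod_{p\mid q}\psi_p$, and let $\omega(q)$ be the number of prime
factors of $q$. Since Ramanujan sums are multiplicative,
\begin{equation}\label{eq:ram}
\psi_q(x)=\frac{(-1)^{\omega(q)}}{\varphi(q)}
\sum_{\substack{1\le a\le q\\(a,q)=1}}e\Big(\frac{ax}{q}\Big).
\end{equation}
Define
$$
J=\sum_{q\in\mathcal{Q},\ q\le Z}\frac1{\varphi(q)},\qquad
\nu=\frac1{J^2}\Big(\sum_{q\in\mathcal{Q},\ q\le Z}\psi_q\Big)^2.
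$$
The lower bound for $J$ is Property 6. If $x$ is divisible by no prime of
$[R_2,Z]$, then $\psi_q(x)=1/\varphi(q)$ for each $q$ in the sum, which gives i).

By looking at the two values of $\psi_p$, one checks that
$$
\psi_p^2=\frac1{p-1}-\frac{p-2}{p-1}\,\psi_p.
$$
Hence, for $q_1,q_2\in\mathcal{Q}$,
$$
\psi_{q_1}\psi_{q_2}=\sum_{h\mid(q_1,q_2)}
\frac{\beta(q_1,q_2,h)}{\varphi(h)}\,\psi_{[q_1,q_2]/h},
\qquad|\beta(q_1,q_2,h)|\le1.
$$
For given $q$ and $h$, at most $3^{\omega(q)}$ pairs $(q_1,q_2)$ satisfy
$h\mid(q_1,q_2)$ and $[q_1,q_2]=qh$. The values of $h$ occurring in the
expansion of $\nu$ belong to $\mathcal{Q}$ and do not exceed $Z$. Summing over
them, we get
$$
\nu=\sum_{q\in\mathcal{Q},\ q\le Z^2}\gamma_q\psi_q,
\qquad|\gamma_q|\le\frac{3^{\omega(q)}}{J}.
$$
In view of \eqref{eq:ram}, the expansion in ii) holds with $\alpha_q=0$ for
$q\notin\mathcal{Q}$ and
$$
|\alpha_q|\le\frac1J\prod_{p\mid q}\frac3{p-1}\qquad(q\in\mathcal{Q}).
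$$
Each factor of this product is at most $3/(R_2-1)\le4/R_2\le1$, and the lemma
follows.
\end{proof}

\medskip
\noindent\textbf{Second step:} We bound the number of sifted elements of $D$.
The large sieve has long been used to count primes among sums of two sets (see
for instance \cite{PSS}). What matters here is that $A$ may have density as low
as $1/R_2$ in its interval, while the loss is only $\log R_2$.

\begin{lemma}\label{lem7}
Let $1<Z\le n^{1/4}$, and let $D_Z$ be the set of the elements of $D$ which are
divisible by no prime of $[R_2,Z]$. Then
$$
|D_Z|\ll|D+A|\,\frac{\log R_2}{\log Z}.
$$
\end{lemma}

\begin{proof}
Put $X=D+A$. For a finite set $Y\subset\Z$, write
$S_Y(\xi)=\sum_{y\in Y}e(\xi y)$. Every $d\in D$ has $n$ representations
$d=x-y$ with $x\in X$ and $y\in A$. So Lemma \ref{lem6} gives
\begin{align*}
n|D_Z|&\le\sum_{x\in X}\sum_{y\in A}\nu(x-y)\\
&\le\frac{n|X|}{J}+\frac4{R_2J}\sum_{1<q\le Z^2}\
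\sum_{\substack{1\le a\le q\\(a,q)=1}}
\Big|S_X\Big(\frac aq\Big)\Big|\,\Big|S_A\Big(\frac aq\Big)\Big|.
\end{align*}
By the Cauchy--Schwarz inequality, Property 7 and \eqref{eq:small}, the last
double sum is at most
$$
(3N+Z^4)\sqrt{n|X|}\le4R_2n|X|,
$$
where we used $n\le|X|$. Therefore $|D_Z|\le17|X|/J$, as required.
\end{proof}

\medskip
\noindent\textbf{Third step:} Call a prime $p\in(L,2L]$ exceptional if it
divides a nonzero element of $D$. By Property 1, $\Z/p\Z$ is an $s$-model of $A$
for every other prime of this interval. We show that the number of exceptional
primes is
\begin{equation}\label{eq:bad}
\ll|D+A|\,\frac{\log R_2}{\log L}.
\end{equation}

If $L<n$, this follows from Property 5, since $n\le|D+A|$.

If $n\le L\le R_2^2$, then every $d\in D$ satisfies $|d|<R_2^3$. A nonzero $d$
has at most $3\log R_2/\log L$ prime factors larger than $L$, and
\eqref{eq:bad} follows from $|D|\le|D+A|$.

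There remains the case where $L\ge n$ and $L>R_2^2$. We may suppose that an
exceptional prime exists. Then $L<R_2n$ by \eqref{eq:small}, so that
$n>\sqrt L$, and Lemma \ref{lem7} applies with $Z=L^{1/8}$. For each
exceptional prime $p$, choose a nonzero multiple $d_p\in D$ of $p$. We have
$$
\frac{|d_p|}{p}<\frac{R_2n}{L}\le R_2
\qquad\text{and}\qquad p>\max(R_2,Z).
$$
Hence $d_p\in D_Z$, and $p$ is the largest prime factor of $d_p$. So the map
$p\mapsto d_p$ is injective, and Lemma \ref{lem7} gives \eqref{eq:bad}.

By \eqref{eq:R}, the estimate \eqref{eq:bad} is assertion i) of
Theorem \ref{th1} with $C=C_1$. Now take for $L$ a sufficiently large absolute
multiple of $\Theta$. By Property 5, some prime of $(L,2L]$ is not exceptional.
Together with Property 2, this proves ii).\qed

\section{\bf Groups with torsion: proof of Theorem \ref{th2}}\label{s5}

We begin with assertion i). The torsion is handled by dividing by a maximal
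subgroup which avoids $sA-sA$, as Green and Ruzsa \cite{GR} do in
$\mathbb{F}_2^n$. The free part is then handled by Theorem \ref{th1}.

Let $c$ be the cardinality of $\{qx\,:\,x\in T\}$ and put $D=sA-sA$. We write
the group generated by $A$ as $\Z^\rho\oplus T_0$ with $T_0$ finite, and we let
$V=\{x\in T_0\,:\,qx=0\}$. Then $|T_0|\le c|V|$. Choose a subgroup $H$ of $V$
which is maximal subject to $H\cap D=\{0\}$.

Let $p$ be a prime dividing $q$, and let $x\in V\smallsetminus H$ satisfy
$px=0$. By maximality, $H+\langle x\rangle$ contains a nonzero element $d=h+jx$
of $D$, and $p\nmid j$ because $d\notin H$. Inverting $j$ modulo $p$, we find
that $x\in(p-1)D+H$. This also holds for $x\in H$, since $0\in D$. As $q$ is
squarefree, every element of $V$ is a sum of one such $x$ for each prime
$p\mid q$. It follows that $V\subset qD+H$, where $qD$ is the $q$-fold sumset.

Reduction modulo $H$ is a Freiman $s$-isomorphism on $A$. Replacing $A$, $T_0$
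and $V$ by their images, we may therefore assume that
$$
A\subset\Z^\rho\oplus T_0,\qquad V\subset qD,\qquad|T_0|\le c|V|,
$$
where $V$ is still a subgroup of $T_0$. Let $B$ be the projection of $A$ on
$\Z^\rho$. We have $|A|\le c|B||V|$, and Property 2 gives
\begin{equation}\label{eq:proj}
|kB-lB|\,|V|\le|kA-lA+V|\le K^{k+l+2qs}|A|.
\end{equation}
In particular $|B+B|\le K_1|B|$ with $K_1=cK^{2qs+2}$. By Theorem \ref{th1},
there is a Freiman $s$-isomorphism $\phi$ from $B$ into $\Z/\ell\Z$ for some
prime
$$
\ell\ll sK_1^2\,|(s+1)B-sB|.
$$
The map $(b,t)\mapsto(\phi(b),t)$ is a Freiman $s$-isomorphism from $A$ into
$\Z/\ell\Z\oplus T_0$. Using \eqref{eq:proj} once more, we obtain
$$
m_s(A)\le\ell\,|T_0|\ll c^3s\,K^{(6q+2)s+5}|A|.
$$
Since $K\ge2$, this proves i).

\medskip
We turn to assertion ii). We force elements of prescribed order into every
model by means of a chain of relations, a device which appears in \cite{GR} and
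in \cite{HH}. To keep the doubling small we use chains of logarithmic length.

\begin{lemma}\label{lem8}
For every integer $m\ge2$ there is a set of integers $I_m$, containing $0$, $1$
and $m$, such that $|I_m|\le4\log_2m$ and the following holds. If a set $A$
contains $\{jx\,:\,j\in I_m\}$ and $\phi$ is a Freiman $2$-isomorphism on $A$
with $\phi(0)=0$, then $\phi(mx)=m\phi(x)$.
\end{lemma}

\begin{proof}
Let $I_m$ consist of the numbers $\lfloor m/2^i\rfloor$ for $i\ge0$ and
$2\lfloor m/2^i\rfloor$ for $i\ge1$. It has at most
$2\log_2m+2\le4\log_2m$ elements. Each $j\in I_m$ with $j>1$ is a sum $j'+j''$
of two smaller elements of $I_m$. The relation $jx+0=j'x+j''x$ then gives
$\phi(jx)=j\phi(x)$ by induction on $j$.
\end{proof}

We also put $I_1=\{0,1\}$. In what follows, $\phi$ is a Freiman $2$-isomorphism
from the set $A$ under consideration into a finite group $G$, translated so
that $\phi(0)=0$.

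Suppose first that the orders of the elements of $T$ are unbounded. Then $T$
has elements $x$ of arbitrarily large prime power order $m=p^k$. Take
$$
A=\{jx\,:\,j\in I_m\cup I_{m/p}\},\qquad K=8\log_2m.
$$
We have $|A|\le K$, and hence $|A+A|\le K|A|$. By Lemma \ref{lem8},
$$
m\phi(x)=\phi(0)=0,\qquad\frac mp\,\phi(x)=\phi\Big(\frac mp\,x\Big)\ne0.
$$
So $\phi(x)$ has order $m$, and $|G|\ge m=2^{K/8}\ge2^{K/9}|A|$ when $m$ is
large.

Suppose now that $T$ has finite exponent. By the Pr\"ufer--Baer theorem, $T$ is
a direct sum of cyclic groups of prime power order. Let $q$ be the product of
the primes dividing the exponent. By assumption $\{qx\,:\,x\in T\}$ is
infinite, so infinitely many summands have an order which is not prime. Thus
there is a prime $p$ such that, for every $r$, the group $T$ contains
independent elements $x_1,\dots,x_r$ of order $p^2$. Take
$$
V=\langle px_1,\dots,px_r\rangle,\qquad
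X=\{jx_i\,:\,j\in I_p,\ 1\le i\le r\},\qquad A=V\cup X.
$$
Here $|V|=p^r$ and $|X|\le4r\log_2p$. For large $r$ we have $|X|^2\le|V|$, so
that $|A|\le2p^r$ and
$$
|A+A|\le|V|+|X||V|+|X|^2\le K|A|,\qquad K=4r\log_2p+2.
$$
The restriction of $\phi$ to $V$ is an injective homomorphism, and
$p\phi(x_i)=\phi(px_i)$ by Lemma \ref{lem8}. Hence multiplication by $p$ maps
the group generated by $\phi(x_1),\dots,\phi(x_r)$ onto $\phi(V)$, and its
kernel in this group contains $\phi(V)$. For large $r$ we get
$$
|G|\ge p^{2r}\ge\tfrac12\,p^r|A|\ge2^{K/9}|A|.
$$
This completes the proof of Theorem \ref{th2}.\qed

\medskip
It remains to deduce Corollary \ref{cor3}. With the notation of
Lemma \ref{lem4}, Property 1 shows that $\Z/N\Z\oplus F$ is an $s$-model of $A$.
Hence $f(s,K)\le R$. In the other direction, the first construction above,
with $m=2^{\lfloor K/8\rfloor}$, gives $f(s,K)\ge2^{\lfloor K/8\rfloor}/K$ for
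$K\ge8$. By \eqref{eq:R}, both bounds are of the form $\exp(K^{1+o(1)})$.

This lower bound is also attained by arbitrarily large sets. Indeed, if $F$ is
any group of odd order, then $A\times F$ has the same doubling constant as $A$,
and each of its $2$-models contains both a copy of $F$ and an element of
order $m$.

\begin{thebibliography}{99}

\bibitem{GR} B. Green and I. Z. Ruzsa, Freiman's theorem in an arbitrary
abelian group, \emph{J. London Math. Soc.} (2) \textbf{75} (2007), 163--175.

\bibitem{GL} P. M. Gruber and C. G. Lekkerkerker, \emph{Geometry of numbers},
second edition, North-Holland, Amsterdam, 1987.

\bibitem{HH} N. Hegyv\'ari and F. Hennecart, A note on Freiman models in
Heisenberg groups, \emph{Israel J. Math.} \textbf{189} (2012), 397--411.

\bibitem{MV2} H. L. Montgomery and R. C. Vaughan, The large sieve,
\emph{Mathematika} \textbf{20} (1973), 119--134.

\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{Multiplicative number
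theory I. Classical theory}, Cambridge University Press, Cambridge, 2007.

\bibitem{PSS} C. Pomerance, A. S\'ark\"ozy and C. L. Stewart, On divisors of
sums of integers III, \emph{Pacific J. Math.} \textbf{133} (1988), 363--379.

\bibitem{RR} O. Ramar\'e and I. Z. Ruzsa, Additive properties of dense subsets
of sifted sequences, \emph{J. Th\'eor. Nombres Bordeaux} \textbf{13} (2001),
559--581.

\bibitem{Ru} I. Z. Ruzsa, Arithmetical progressions and the number of sums,
\emph{Period. Math. Hungar.} \textbf{25} (1992), 105--111.

\bibitem{Sa} T. Sanders, On the Bogolyubov--Ruzsa lemma, \emph{Anal. PDE}
\textbf{5} (2012), 627--655.

\bibitem{Sc} T. Schoen, Near optimal bounds in Freiman's theorem,
\emph{Duke Math. J.} \textbf{158} (2011), 1--12.

\bibitem{TV} T. Tao and V. H. Vu, \emph{Additive combinatorics}, Cambridge
University Press, Cambridge, 2006.

\bibitem{Te} G. Tenenbaum, \emph{Introduction to analytic and probabilistic
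number theory}, third edition, American Mathematical Society, Providence, 2015.

\end{thebibliography}

\end{document}
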